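\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hent}{\operatorname{H}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sg}[1]{\langle #1\rangle}
\newcommand{\sub}{\subseteq}

\title[A quasi-polynomial form of the gap conjecture]{Slow Growth of Balls and of Entropy: a Quasi-Polynomial Form of the Gap Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grigorchuk's gap conjecture predicts that in a group which is not virtually nilpotent, a ball of radius polynomial in $D$ has at least $e^D$ elements. We prove this with a radius that is quasi-polynomial in $D$. More precisely, if a finite symmetric generating set $S\ni 1$ satisfies
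\[
|S^n|\le \exp\big(\exp((\log n)^{1/40})\big)
\]
for a single $n$ larger than an absolute constant, then the group is virtually nilpotent.

The proof embeds a ball almost homomorphically in an orthogonal group of small dimension, and shows by a moment inequality and an induction on centralizers that the image cannot be discrete.

As an application, random walks on groups that are not virtually nilpotent have entropy at least $\exp((\log n)^{1/41})$ at time $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a finite symmetric generating set of a group $G$, with $1\in S$. By Gromov's theorem \cite{Gromov}, the \textbf{growth function} $|S^n|$ is polynomially bounded exactly when $G$ is virtually nilpotent. How slowly can the other groups grow? Grigorchuk's \textbf{gap conjecture} \cite{Grigorchuk} asserts that there is $\beta>0$ such that growth slower than $\exp(n^\beta)$ is polynomial.

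The conjecture is known for some classes of groups. Eberhard, Maini, Sabatini and Tracey \cite{EMST} proved it for groups acting faithfully on rooted trees of bounded degree, and deduced it for residually finite groups from Babai's conjecture on diameters. For arbitrary groups, the best published bound we know of is that of Shalom and Tao \cite{ShalomTao}, namely $|S^n|\ge n^{c(\log\log n)^c}$.
\medskip

The same question can be asked about the entropy $\Hent(\mu^{*n})$ of a random walk. Blachar \cite{Blachar} showed that $\Hent(\mu^{*2n})\le\Hent(\mu^{*n})+\log K$ at one large scale forces virtual nilpotence. He deduced that on all other groups $\Hent(\mu^{*n})/\log n\to\infty$, uniformly given the least positive value of $\mu$. His proof uses the structure theorem for approximate groups \cite{BGT} and gives no rate, and he asked for quantitative estimates.

\subsection{Main results}

The gap conjecture predicts that $\log|S^n|$ is at least a power of $n$. We obtain a power of $\log n$ in the exponent.

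\begin{thm}\label{thm:gap}
There is an absolute constant $n_0$ with the following property. If $G$ is generated by a finite symmetric set $S\ni1$, and
\[
\log|S^n|\le\exp\big((\log n)^{1/40}\big)
\]
for some $n\ge n_0$, then $G$ is virtually nilpotent.
\end{thm}

This is deduced from a structure theorem which also has content for finite groups.

\begin{thm}\label{thm:main}
There is an absolute constant $D_0$ with the following property. Let $G\ne1$ be generated by a finite symmetric set $S\ni1$. Suppose that $|S^n|\le e^D$, where $D\ge D_0$ and $n\ge\exp((\log D)^{36})$. Then $G$ has a nontrivial normal subgroup which either is contained in $S^n$, or is abelian and contains a nontrivial element of $S^n$.
\end{thm}

\begin{rem}
The gap conjecture itself remains open, and the exponents above are not optimized. The proof depends on the classification of finite simple groups, through Theorem~\ref{thm:cited} below.
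\end{rem}

\subsection{Applications}

Below, $\mu$ is a finitely supported symmetric probability measure whose support generates $G$, and $\mu_{\min}$ is its least positive value. The first application makes the entropy gap of \cite{Blachar} explicit.

\begin{cor}\label{cor:entropy}
There is an absolute constant $n_1$ such that, if $G$ is not virtually nilpotent, then
\[
\Hent(\mu^{*n})\ge\exp\big((\log n)^{1/41}\big)\qquad\text{for all } n\ge\max\{n_1,\mu_{\min}^{-4}\}.
\]
\end{cor}

The next one lets the doubling constant grow quickly. Unlike the main theorem of \cite{Blachar}, it assumes the inequality at all large scales.

\begin{cor}\label{cor:doubling}
If $\Hent(\mu^{*2n})\le\Hent(\mu^{*n})+\exp((\log n)^{1/42})$ for all large $n$, then $G$ is virtually nilpotent.
\end{cor}

For a nonabelian finite simple group, Theorem~\ref{thm:main} says that every connected Cayley graph has diameter at most $\exp(O((\log\log|G|)^{36}))$. For alternating groups a better bound is due to Helfgott and Seress \cite{HS}, and we use it. For groups of Lie type of rank $r$ over $\mathbb F_q$, compare the bound $q^{O(r\log^2r)}$ of \cite{HMPQ}.

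\subsection*{Proof sketch and structure of the paper}

Take a minimal counterexample to Theorem~\ref{thm:main}. In Section~\ref{sec:chart} we map a ball almost homomorphically and discretely into $O(d)$, where $d$ is much smaller than the logarithm of the size of the ball. This builds on the harmonic cocycles of Kleiner, Ozawa and Erschler--Ozawa \cite{Kleiner,Ozawa,EO}, on the entropy inequality of \cite{BDKY}, and on Gleason's convolution argument as used in \cite{BGT}.

A finite subgroup of $O(d)$ has an abelian subgroup of index $e^{O(d\log 2d)}$. We aim at a similar bound for our ball, which would be a contradiction. Section~\ref{sec:tame} proves it for subgroups to which the induction hypothesis applies; induction through subgroups is also the strategy of \cite{HS}. In Section~\ref{sec:proof} we show that centralizers are such subgroups. Conjugacy classes are then very large, so the high moments of the character are almost constant.

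Section~\ref{sec:moments} shows that constant moments can only come from correlation with a fixed vector. Its proof adapts the product test of Harrow and Montanaro \cite{HM} and reweighting by random linear forms, as in \cite{BKS}. This yields nontrivial elements close to the identity, which is the contradiction. Theorem~\ref{thm:gap} and the corollaries are proved in Section~\ref{sec:apps}.

\subsection*{Notations}

We write $B(r)=S^{\lfloor r\rfloor}$, $B_\lambda=B(e^\lambda)$, $y^x=x^{-1}yx$ and $[x,y]=x^{-1}y^{-1}xy$. For operators, $[\cdot,\cdot]$ is the additive commutator, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. A \textbf{state} is a positive operator of trace one. The constants $c,C>0$ and those in $O(\cdot)$ are absolute.

\section{Short generators and basic subgroups}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:proof}, $D$ is larger than an absolute constant and
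\[
\ell=\log D,\qquad Q=D^3,\qquad \eps=e^{-\ell^3},\qquad w=\ell^{25}.
\]
We assume that every ball we use has at most $e^D$ elements. In Section~\ref{sec:proof} all of them lie in one ball of this size.

Besides textbook results, we use the following.

\begin{thm}\label{thm:cited}\leavevmode
\begin{enumerate}
\item \cite{HS} Every connected Cayley graph of a transitive permutation group of degree $m\ge3$ has diameter at most $\exp(O((\log m)^4\log\log m))$.
\item \cite{Collins} A finite subgroup of $\mathrm{GL}_d(\mathbb C)$ has an abelian subgroup of index $e^{O(d\log 2d)}$.
\item \cite{LS} A nonabelian finite simple group with a nontrivial complex projective representation of dimension $d$ is alternating of degree $O(d)$, or has order $e^{O(\log^22d)}$.
\item \cite{Kazhdan} A map from a finite group to $U(d)$ which is multiplicative up to a sufficiently small $\eta$ in operator norm is uniformly within $O(\eta)$ of a homomorphism.
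\end{enumerate}
\end{thm}

The first two parts of the next lemma go back to Babai--Szemer\'edi \cite{BS} and Milnor \cite{Milnor}.

\begin{lem}\label{lem:short}
Let $X,Y$ be subsets of a ball, with $X$ symmetric and $1\in X$.
\begin{enumerate}
\item There are at most $2D$ elements of $Y$ such that each $y\in Y$ is a product of at most $4D$ of them and their inverses.
\item If $Y\sub H=\sg X$, the normal closure of $Y$ in $H$ is generated by at most $2D$ elements $y^x$, with $y\in Y$ and $x\in X^{2D}$. In particular, if the normal closure of $y$ is nonabelian, then $[y,y^x]\ne1$ for some $x\in X^{4D}$. The same holds in quotients of $H$.
\item For integers $r,t$ and $k\ge D$, some $r'\in[t,t+kr]$ satisfies $|B(r'+r)|\le(1+2D/k)|B(r')|$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $y_1,\dots,y_i$, let $C_i$ be the set of subproducts $y_1^{e_1}\cdots y_i^{e_i}$ with $e_j\in\{0,1\}$. If $y_{i+1}\notin C_i^{-1}C_i$, then $|C_{i+1}|=2|C_i|$, and this can happen at most $2D$ times. For (1), choose such $y_{i+1}\in Y$ for as long as possible. For (2), choose $y_{i+1}\notin\sg{y_1,\dots,y_i}$ among the elements of $Y$ and the $X$-conjugates of the earlier $y_j$. Part (3) is the pigeonhole principle.
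\end{proof}

\begin{defn}
Let $Z\trianglelefteq H\le G$. A nontrivial normal subgroup of $H/Z$ is \textbf{$\Lambda$-basic} if it is contained in the image of $H\cap B_\Lambda$, or is abelian and contains a nontrivial element of this image.
\end{defn}

\begin{lem}\label{lem:normal}
Let $H=\sg X$ with $X\sub B_\Lambda$, and let $Z<K$ be normal in $H$. If $K/Z$ has a $\Lambda$-basic subgroup $M$, then $K/Z$ contains a $(\Lambda+O(\ell))$-basic subgroup of $H/Z$.
\end{lem}

\begin{proof}
Work modulo $Z$, and let $Y$ be the part of $M$ in the image of $H\cap B_\Lambda$. The normal closure of $Y$ in $H$ lies in a product of at most $2D$ subgroups $M^x$, $x\in X^{2D}$, each normal in $K$. If $Y=M$, we are done. If $M$ is abelian, the product is nilpotent of class at most $2D$ by Fitting's theorem, so its derived length is $O(\ell)$. Start from $1\ne y\in Y$, and replace $y$ by $[y,y^x]\neq1$, $x\in X^{4D}$, as long as its normal closure is nonabelian. This stops after $O(\ell)$ steps.
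\end{proof}

\section{Almost representations of small dimension}\label{sec:chart}

Let $\pi$ be the left regular representation on the real space $\ell^2(G)$.

\begin{prop}\label{prop:chart}
Suppose that $G\neq1$ has no $(\Lambda+2w)$-basic subgroup, and put $D'=\log|B_{\Lambda+2w}|$. Then there are a subspace $V\sub\ell^2(G)$ of dimension $1\le d\le\ell^7D'/w$, with orthogonal projection $P$, and a map $\phi\colon B_\Lambda\to O(V)$, such that for $g\in B_\Lambda$,
\[
\|(\pi(g)-\phi(g))P\|\le\eps,\qquad\text{and}\qquad\|\phi(g)-1\|\ge\tfrac1{10}\ \text{ if }g\ne1.
\]
\end{prop}

We call this data a \textbf{chart} on $B_\Lambda$. Note that $\phi$ is multiplicative up to $3\eps$, and that $d\le D$.

Put $\delta=e^{-w/3}$, $\delta'=\delta/Q$ and $m=\lceil10D\rceil$. For a unit vector $\xi$, write $b(g)=\pi(g)\xi-\xi$, $\|g\|=|b(g)|$ and $U_t=\{g:\|g\|\le t\}$. We first choose $\xi$ so that $b$ is almost harmonic for a measure which sees all of $U_{\delta'}$.

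\begin{lem}\label{lem:vector}
There are a unit vector $\xi$ and a finitely supported symmetric probability measure $\mu$ such that:
\begin{enumerate}
\item $U_1\sub B_{\Lambda+2w}$;
\item $\supp\mu\sub U_{Q\delta}$, $\E_\mu|b|^2\le\delta^2$ and $|\E_\mu b|=O(\delta^2)$;
\item if $\mu(\Gamma)\ge1-1/Q$, then each element of $B_{\Lambda+w}\cup U_{\delta'}$ is a product of at most $Q$ elements of $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:short}(1) to $B_{\Lambda+w}$, and let $\mu_0$ be uniform on the resulting elements and their inverses. Put $R=e^{\Lambda+2w}$, $\Omega=B(R/2)$, $\omega(g)=(1-\|g\|^2/\delta^2)_+$ and $Z_j=\sum_{g\in B(R)}\omega(g)^j$. On the unit sphere consider
\[
\Phi(\xi)=\tfrac1m\log Z_m-\delta^{-2}\,\E_{g\sim\mu_0}\|g\|^2-30\,|\mathbf 1_{G\setminus\Omega}\,\xi|^2 .
\]
The first term lies in $[0,0.1]$. The normalized indicator of a ball given by Lemma~\ref{lem:short}(3) shows that $\sup\Phi\ge-0.05$. By Ekeland's principle, there is $\xi$ with $\Phi(\xi)\ge-0.1$ at which the tangential gradient has norm at most $1$.

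Then $|\mathbf 1_{G\setminus\Omega}\xi|^2\le0.01$, so $\|g\|\le1$ forces $g\Omega\cap\Omega\ne\emptyset$. This gives (1). Also $\E_{\mu_0}\|g\|^2\le\delta^2$.

Let $\mu_1=\omega^{m-1}/Z_{m-1}$. The set $\{\omega<1/2\}$ has $\mu_1$-measure at most $e^D2^{1-m}<0.01$, so $\kappa=Z_{m-1}/Z_m\in[1,3]$. Put $\mu=(\kappa\mu_1+\mu_0)/(1+\kappa)$. The first two claims of (2) are clear. We have
\[
\nabla\Phi=4(1+\kappa)\delta^{-2}\,\E_\mu b-60\cdot\mathbf 1_{G\setminus\Omega}\,\xi,\qquad \langle\E_\mu b,\xi\rangle=-\tfrac12\E_\mu|b|^2,
\]
which gives the third.

For (3), note that $\Gamma\supseteq\supp\mu_0$, which settles $B_{\Lambda+w}$. If $x\in U_{\delta'}$ and $\omega(g)\ge1/2$, then $\omega(xg)\ge\omega(g)-3/Q$, so $\mu_1(xg)\ge\mu_1(g)/2$. Hence some $g$ satisfies $xg,g^{-1}\in\Gamma$.
\end{proof}

\begin{lem}\label{lem:subspace}
There is an orthogonal projection $P$ of rank at most $\ell^7D'/w$ such that every $g\in B_{\Lambda+w}\cup U_{\delta'}$ satisfies
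\[
\|[P,\pi(g)]\|\le\eps^2,\qquad |(1-P)b(g)|\le\eps^2\delta,\qquad \|g\|\le Q^2\delta.
\]
\end{lem}

\begin{proof}
Let $a=b/\delta$, let $s\sim\mu$, and let $R_n$ be the $\mu$-random walk. Put
\[
\Sigma=\E\,a(s)a(s)^*,\qquad T(Y)=\E\,\pi(s)Y\pi(s)^*,\qquad \Sigma_n=\frac1n\sum_{j<n}T^j\Sigma,
\]
and $\mathcal E(Y)^2=\E\|[\pi(s),Y]\|_2^2=2\langle(1-T)Y,Y\rangle$. Since $T$ is a self-adjoint contraction and $\Tr\Sigma\le1$,
\begin{equation}\label{eq:inv}
\mathcal E(\Sigma_n)\le2n^{-1/2},\qquad|\Tr Y(\Sigma_n-\Sigma)|\le n^{1/2}\mathcal E(Y).
\end{equation}
For $n\le2\delta^{-1/4}$, the vector $a(R_n)$ is a martingale plus a term of norm at most $\delta^{1/2}$. Thus for every vector $v$,
\begin{equation}\label{eq:var}
|\E\,a(R_n)|\le\delta^{1/2},\qquad \E\langle a(R_n),v\rangle^2\le2n\langle\Sigma_nv,v\rangle+|v|^2.
\end{equation}
Also $R_n\in U_1$, so $\Hent(R_n)\le D'$. Let $\Delta_n=\Hent(R_{n+1})-\Hent(R_n)\ge0$, $K=\lceil20\ell^3\rceil$ and $d_0=100KD'/w$. Split $[0,w/12]$ into $2K+1$ equal intervals, and pick $\log n_i$ from every second one. This gives times $\delta^{-1/4}\ge n_1>\dots>n_K\ge e^{100K}$ with $n_i\ge e^{100K}n_{i+1}$ and $n_i\Delta_{n_i}\le d_0$.

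We claim that if $n=n_i$ and a projection $\bar P$ satisfies $\bar P\Sigma_n\bar P\le\lambda$, then
\begin{equation}\label{eq:CR}
\mathfrak m:=\Tr\bar P\Sigma\le20d_0\lambda+4^{-K}.
\end{equation}
Put $f_s(x)=\langle a(x),\bar Pa(s)\rangle$. On average over $s$, the means of $f_s$ under $s\mu^{*n}$ and $\mu^{*(n+1)}$ differ by $\mathfrak m+O(Q\delta^{1/2})$. By \eqref{eq:inv} and \eqref{eq:var}, the two second moments add up to at most $6n\lambda\mathfrak m+20Q^4n^{1/2}$ on average. The average of $|\sqrt{s\mu^{*n}}-\sqrt{\mu^{*(n+1)}}|^2$ is at most the average relative entropy, which is $\Delta_n$. Cauchy--Schwarz now gives
\[
(\mathfrak m-O(Q\delta^{1/2}))^2\le12d_0\lambda\mathfrak m+Q^5n^{-1/2},
\]
and \eqref{eq:CR} follows.

We construct projections $0=P_0\le\dots\le P_K$ with $\Tr(1-P_i)\Sigma\le2^{-i}$, and with $\mathcal E(P_i)\le4^{K+1}n_i^{-1/2}$ for $i\geq1$. Given $P_i$, let $n=n_{i+1}$ and $Y=(1-P_i)\Sigma_n(1-P_i)$. By \eqref{eq:inv}, $\Tr Y\le2^{1-i}$ and $\mathcal E(Y)\le3n^{-1/2}$. Let $\lambda=2^{-i}/(100d_0)$. At most $400d_0$ eigenvalues of $Y$ exceed $\lambda/2$, so the spectrum has a gap of length $4^{-K}$ in $[\lambda/2,\lambda]$. The spectral projection $P'$ above this gap has $\mathcal E(P')\le4^K\mathcal E(Y)$. By \eqref{eq:CR}, $P_{i+1}=P_i+P'$ is as required.

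Take $P=P_K$, of rank at most $400Kd_0$. By Markov's inequality, both $\|[P,\pi(s)]\|$ and $|(1-P)a(s)|$ are at most $2^{-K/3}$ with probability at least $1-1/Q$. The lemma follows from Lemma~\ref{lem:vector}(2),(3) and the identity $b(xy)=b(x)+\pi(x)b(y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chart}]
For $g\in B_{\Lambda+w}$, let $\phi(g)$ be the orthogonal polar factor of $P\pi(g)P$. It remains to prove the lower bound, which also gives $d\ge1$.

Suppose that $1\ne t_0\in B_\Lambda$ and $\|\phi(t_0)-1\|<1/10$. There are no basic subgroups, so for $i\le5\ell$ we can define $t_{i+1}=[t_i,t_i^{x_i}]\ne1$ with $x_i\in B(4D)$. We have $\|\phi(t_{i+1})-1\|\le2\|\phi(t_i)-1\|^2+O(\eps)$. So for $i_0=\lceil\ell\rceil$, the conjugates $t$ of $t_{i_0}$ by $B(2Q)$ satisfy $\|(\pi(t)-1)P\|=O(\eps)$.

Let $\mathcal T$ be the set of conjugates of $t_{i_0+1}$ by $B(Q)$. For any $t,t',x$,
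\[
\|[t,t']\|=|(\pi(t)-1)b(t')-(\pi(t')-1)b(t)|,\qquad \|t^x\|=|b(t)+(\pi(t)-1)b(x)|.
\]
Lemma~\ref{lem:subspace} therefore gives $\|y^x\|\le Q^3\eps\delta$ for all $y\in\mathcal T$ and $x\in U_{\delta'}$.

Let $k=\lceil\log_2D\rceil$ and $\delta''=\delta'/(3\cdot2^k)$. Let $F_0$ be the probability measure proportional to $(1-\|g\|/\delta'')_+^m$, and let $F_{i+1}=F_i*F_i$. The commutators of depth $0$ are the elements of $\mathcal T$, and those of depth $i+1$ are the commutators of two of depth $i$. We claim that for $y$ of depth $i\le k$,
\begin{equation}\label{eq:gleason}
\|(y^x-1)F_i\|_1\le\tfrac12\,5^{-2^i}\qquad\text{whenever }\|x\|\le\delta'-3\cdot2^i\delta''.
\end{equation}
For $i=0$, translation by $y^x$ changes $F_0$ by a factor close to $1$ outside a set of measure $0.01$, as in Lemma~\ref{lem:vector}.

For the inductive step, let $y^x=[p,q]$, where $p,q$ are the $x$-conjugates of two commutators of depth $i$. The left side of \eqref{eq:gleason} is the norm of $\big((p-1)(q-1)-(q-1)(p-1)\big)F_{i+1}$, and
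\[
(p-1)(q-1)F_{i+1}=\sum_z\big((q-1)F_i\big)(z)\;z\,(p^z-1)F_i .
\]
The supports of $F_i$ and $qF_i$ meet, so every $z$ in the sum has $\|z\|\le3\cdot2^i\delta''$. Thus the induction hypothesis applies to $p^z$. The other term is symmetric, and \eqref{eq:gleason} follows.

By \eqref{eq:gleason}, a product of at most $e^D$ commutators of depth $k$ and their inverses moves $F_k$ by less than $1$. It therefore lies in $U_{\delta'}$, a set of at most $e^D$ elements. Hence the whole group generated by these commutators lies in $U_{\delta'}\sub B_{\Lambda+2w}$. By Lemma~\ref{lem:short}(2), this group contains the normal closure of $t_{i_0+1+k}$, which is thus basic. This is a contradiction.
\end{proof}

\section{Tame subgroups}\label{sec:tame}

In this section $X\sub B_\beta$ is symmetric and contains $1$, $H=\sg X$, $r_0=\exp(\ell^{10})$ and $\Lambda\ge\beta+\ell^{11}$.

\begin{defn}
The pair $(H,X)$ is \textbf{$\Lambda$-tame} if, whenever $Z<K$ are normal in $H$ and $K$ is the normal closure of a subset of $X^{r_0}$, the group $K/Z$ contains a $\Lambda$-basic subgroup of $H/Z$.
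\end{defn}

\begin{prop}\label{prop:tame}
Suppose that $(H,X)$ is $\Lambda$-tame and that $G$ has a chart of dimension $d$ on $B_{\Lambda+\ell^3}$. Then:
\begin{enumerate}
\item $\log|X|\le d\ell^4$;
\item $(H,X)$ is $(\beta+\ell^{11})$-tame.
\end{enumerate}
\end{prop}

Part (2) will let us transfer information from the largest scale down to the scale of the generators. We begin with a substitute for the generalized Fitting subgroup.

\begin{lem}\label{lem:fitting}
If $(H,X)$ is $\Lambda$-tame, then $H$ has commuting normal subgroups $E,N$ such that:
\begin{enumerate}
\item $E\sub B_{\Lambda+O(\ell)}$ is a central product of quasisimple groups;
\item $N$ is nilpotent of class at most $2$, and is generated by at most $2D$ elements of $B_{\Lambda+1}$;
\item the normal closure of $C_H(EN)\cap X^{r_0}$ in $H$ is abelian.
\end{enumerate}
\end{lem}

\begin{proof}
Consider sequences of pairwise commuting normal subgroups of $H$, none contained in the product of the earlier ones, each of one of two types:
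\begin{itemize}
\item[(a)] the normal closure of an element of $B_\Lambda$, of class at most $2$;
\item[(b)] a central product of quasisimple groups contained in $B(10De^\Lambda)$.
\end{itemize}
Counting subproducts shows that such a sequence has length at most $2D$. Take a longest one, and let $N$ and $E$ be the products of the members of types (a) and (b). Then (1) and (2) hold.

Let $K$ be the normal closure in (3), and let $Z$ be its center. Note that $K$ centralizes $EN$, so $K\cap EN\le Z$. If $K\ne Z$, then $K/Z$ contains a basic subgroup $M/Z$. If it is abelian, the normal closure of an element of $(M\setminus Z)\cap B_\Lambda$ extends the sequence.

Otherwise, passing to a minimal normal subgroup, we may assume that $M/Z$ is a product of nonabelian simple groups and that $M\sub B_\Lambda Z$. Then $M'=[M,M]$ is a finite central product of quasisimple groups, and its commutators lie in $B(4e^\Lambda)$. The law $\nu$ of the commutator of two uniform elements of $M'$ acts on a nontrivial irreducible representation $\chi$ by the scalar $\chi(1)^{-2}\le1/4$. So $|\nu^{*k}|^2\le|M'|^{-1}+16^{-k}$. For $k=\lceil D\rceil$, the support of $\nu^{*k}$ has at most $e^D$ elements, so it is more than half of $M'$. Thus $M'$ has type (b) and extends the sequence. Hence $K=Z$.
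\end{proof}

\begin{lem}\label{lem:abelian}
Given a chart of dimension $d$ on $B_{\lambda+2}$, every set $Y\sub B_\lambda$ of pairwise commuting elements has $\log|Y|=O(d\ell)$.
\end{lem}

\begin{proof}
Let $A_1,\dots,A_m\in\End V$ be orthonormal eigenvectors of the operator $A\mapsto\E_{y\in Y}\langle A,\phi(y)\rangle\phi(y)$, for all eigenvalues at least $Q^{-2}$. Each is a combination of the $\phi(y)$ with coefficients of total size at most $Q$. So the $A_i$ and $A_i^*$ all commute up to $Q^3\eps$. The map $\Psi(A)=\sum_iA_iAA_i^*$ has squared Hilbert--Schmidt norm $m$. With $\Theta=\sum_iA_iA_i^*$,
\[
m\ge\sum_j\|\Psi(A_j)\|_2^2\ge\Tr\Theta^3-1\ge m^3/d^2-1,
\]
so $m\le2d$. At least half of the $\phi(y)$ lie within $1/100$ of the span of the $A_i$. They have norm $\sqrt d$ and are $1/11$-separated, and a volume count finishes the proof.
\end{proof}

\begin{lem}\label{lem:few}
Let $Y\sub B_\lambda$, and suppose there is a chart on $B_{\lambda+C\ell^2}$, with $C$ large. Then there are $O(\ell)$ elements of $\sg Y\cap B_{\lambda+O(\ell^2)}$ such that every $x\in B_{\lambda+1}$ commuting with them commutes with $Y$.
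\end{lem}

\begin{proof}
We may assume $|Y|\le2D$. Let the free group on $Y$ act on $\End V$ by the representation $\tau$ in which $y$ acts as conjugation by $\phi(y)$. Let $T$ be the operator of the lazy simple random walk. Let $k=O(\ell)$ satisfy $0.8^kd\le Q^{-3}$. For $0\le i\le k$, put $\eta_i=Q^{-10(k-i+1)}$, and let $P_i$ be the spectral projection of $1-T$ to $(\eta_i,1]$.

Let $g_i$ be independent random walks of length $t_i=\lceil Q/\eta_i\rceil$. Put $\Pi_0=1$, $\Pi_i=\frac12(1+\tau(g_i))\Pi_{i-1}$ and $h_i^2=\E\|P_i\Pi_i\|_2^2$. We have
\[
\E\|(\tau(g_i)-1)(1-P_{i-1})\|_2^2\le2d^2t_i\eta_{i-1}\le Q^{-6},
\]
and for every fixed operator $A$,
\[
\E\|\tfrac12P_i(1+\tau(g_i))A\|_2^2\le\tfrac14(2+2\|P_iT^{t_i}\|)\|A\|_2^2\le0.6\|A\|_2^2 .
\]
Splitting $\Pi_{i-1}$ by $P_{i-1}$ gives $h_i\le0.8h_{i-1}+Q^{-3}$. So some choice of the $g_i$ has $\|P_k\Pi_k\|\le6Q^{-3}$.

If $x$ commutes with all $g_i$, then $\Pi_k\phi(x)$ is within $e^{O(\ell^2)}\eps$ of $\phi(x)$, and so $\|P_k\phi(x)\|_2\le Q^{-2}$. It follows that $\|\phi([x,y])-1\|<1/10$ for $y\in Y$, which means $[x,y]=1$.
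\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tame}(1)]
Take $E,N$ from Lemma~\ref{lem:fitting}. By Theorem~\ref{thm:cited}(4), $E$ embeds in $U(d)$. By Theorem~\ref{thm:cited}(2) and Lemma~\ref{lem:abelian}, $\log|E|=O(d\ell)$.

Let $Y=N\cap B_\lambda$, where $\lambda=\Lambda+O(\ell^2)$, and take $g_i$ from Lemma~\ref{lem:few}. The map $y\mapsto([g_i,y])_i$ on $Y$ has coordinates in the abelian group $[N,N]$. Its fibers lie in cosets of the center of $\sg Y$. Lemma~\ref{lem:abelian} gives $\log|Y|=O(d\ell^2)$. Hence $\log|EN\cap B_{\Lambda+O(\ell^2)}|=O(d\ell^2)$.

Now take $g_i$ from Lemma~\ref{lem:few} for the generators of $EN$. The map $x\mapsto(g_i^x)_i$ takes $e^{O(d\ell^3)}$ values on $X$. Its fibers lie in translates of the commuting set $C_H(EN)\cap X^2$, and (1) follows.
\end{proof}

For part (2) we use permutation actions. Given normal subgroups $N_1,\dots,N_m$, with $m$ a power of $2$, place them at the leaves of a complete binary tree. At every other node put the commutator of the two children.

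\begin{lem}\label{lem:actions}
Under the assumptions of Proposition~\ref{prop:tame}, the free group on $X$ has $m=e^{O(\ell^2)}$ transitive actions of degree $e^{O(\ell^2)}$ with the following property. If $N_i$ is the image in $H$ of the $i$th kernel, then the subgroup at each node is generated by a subset of $X^{r_0}$, and the subgroup at the root is trivial.
\end{lem}

\begin{proof}
Take $E,N$ from Lemma~\ref{lem:fitting}. Let $Z_0$ be the normal closure in $H$ of $Z(N)\cap B_{\Lambda+5}$. It contains $[N,N]$ and is generated by at most $2D$ elements of $B_{\Lambda+6}$. We construct actions such that every word of length at most $r_0$ lying in all the kernels centralizes $E$, $Z_0$ and $N/Z_0$.

This suffices. By Theorem~\ref{thm:cited}(1) and Schreier's lemma, each kernel is generated by words of length at most $\exp(\ell^9)$. By Lemma~\ref{lem:short}(2), the subgroup at each node is then generated by words of length at most $r_0$ that lie in the kernels below that node. So the subgroup $N^*$ at the root centralizes $E$, $Z_0$ and $N/Z_0$, and hence $[N^*,N^*]$ centralizes $EN$. By Lemma~\ref{lem:fitting}(3), $[N^*,N^*]$ is abelian. Listing the actions four times makes the root trivial.

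\emph{Actions for $E$.} The group $E/Z(E)$ has at most $2D$ simple factors, and Theorem~\ref{thm:cited}(3) applies to each. Take the $3$-cycles of the alternating factors of degree at least $7$, and all elements of the other factors. The group $H$ permutes these $e^{O(\ell^2)}$ elements. An element fixing all of them centralizes $E/Z(E)$, and hence the perfect group $E$. We use the orbits of this action.

\emph{Actions from weights.} We treat two cases together. Either $A=Z_0$ and $\tau(g)$ is left multiplication by $\phi(g)$, or $A=N$ and $\tau(g)$ is conjugation by $\phi(g)$. In both cases $\tau$ acts on $\End(V\otimes\mathbb C)$. Let $a_i$ be the generators of $A$ given above. A \emph{weight} is a function $\chi$ on $A\cap B_{\Lambda+8}$ for which some unit vector $v$ satisfies $\|\tau(a)v-\chi(a)v\|_2\le\eps^{1/3}$ for all $a$.

Put $(x\chi)(a)=\chi(a^x)$ and $r_1=\ell^2r_0$. With $|y|$ the length in $X$, define
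\[
\dist(\chi,\chi')=\max_{|y|\le\ell^4r_1}\ \max_i\ e^{-|y|/r_1}\,|\chi(a_i^y)-\chi'(a_i^y)|.
\]
For $|x|\le r_1/2$ we have $\dist(x\chi,x\chi')\le2\dist(\chi,\chi')+\eps$. Also, $\tau(x)v$ is an approximate eigenvector for $x\chi$. Approximate eigenvectors with well separated eigenvalues are almost orthogonal. So an $\eps^{1/4}$-separated family of such translates of weights has at most $Q$ members.

Fix a weight $\chi$, and let $\mathfrak l(x)=\dist(x\chi,\chi)$. There is $\theta\in[\eps^{1/4},\eps^{1/5}]$ such that $\mathfrak l$ takes no value in $(\theta,10\theta]$ on $X^{8r_0}$. Indeed, otherwise choose $x_t\in X^{8r_0}$ with $\mathfrak l(x_t)\in(1000^t\eps^{1/4},10\cdot1000^t\eps^{1/4}]$, for $1\le t\le T=\lceil\log_2Q\rceil+1$. The $2^T$ translates $x_T^{e_T}\cdots x_1^{e_1}\chi$, $e_t\in\{0,1\}$, are then $\eps^{1/4}$-separated, which is impossible.

It follows that $\mathfrak l(x^{-1}x')\le\theta$ is an equivalence relation on $X^{2r_0}$. It has at most $Q$ classes and is compatible with left multiplication. Every class thus meets $X^Q$, and the free group acts transitively on the classes. A word $x$ of length at most $r_0$ in the kernel has $\mathfrak l(x)\le\theta$.

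We take this action for each member of a maximal $\eps^{1/4}$-separated family of weights, in both cases. A word $x$ of length at most $r_0$ in all the kernels then satisfies
\begin{equation}\label{eq:weights}
|\chi(a_i^{-1}a_i^x)-1|\le\eps^{1/6}\qquad\text{for every weight $\chi$ and every $i$.}
\end{equation}

\emph{There are enough weights.} Let $1\ne c_0\in Z_0\cap B_{\Lambda+8}$, and let $c_1,\dots,c_k$ be given by Lemma~\ref{lem:short}(1) for $Z_0\cap B_{\Lambda+10}$. Split the spectrum of each $\phi(c_t)$ into clusters of diameter at most $d\sqrt\eps$, at mutual distance at least $\sqrt\eps$. The spectral projections $P_{t,j}$ commute with $\phi(N\cap B_{\Lambda+10})$ up to $Q\sqrt\eps$. Let $P_0$ be the projection for a cluster of $\phi(c_0)$ that contains a point at distance at least $1/10$ from $1$.

For $\mathbf j=(j_1,\dots,j_k)$, put $v_{\mathbf j}=P_{k,j_k}\cdots P_{1,j_1}P_0$. Each map $v\mapsto(P_{t,j}v)_j$ is an isometry, and it commutes with left multiplication by $\phi(N\cap B_{\Lambda+10})$ up to $Q^2\sqrt\eps$. So $\sum\|v_{\mathbf j}\|_2^2\ge1$, while
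\[
\sum_{\mathbf j}\|[\phi(a),v_{\mathbf j}]\|_2^2\le Q^8\eps,\qquad \sum_{\mathbf j}\|(\phi(c_t)-z_{t,\mathbf j})v_{\mathbf j}\|_2^2\le Q^8\eps .
\]
Here $a\in N\cap B_{\Lambda+10}$, $0\le t\le k$, and $z_{t,\mathbf j}$ is a point of the relevant cluster. Sum over $t$ and over the elements $a$ given by Lemma~\ref{lem:short}(1).

We find that, up to $\eps^{0.4}$, some normalized $v=v_{\mathbf j}$ commutes with $\phi(N\cap B_{\Lambda+10})$ and is a joint eigenvector of $Z_0\cap B_{\Lambda+10}$. Its weight $\chi$ has $|\chi(c_0)-1|\ge1/20$. Moreover, for each generator $y$ of $N$, the vector $\phi(y)v$ shows that $a\mapsto\chi([y,a^{-1}])$ is a weight of $N$.

Now \eqref{eq:weights} for $Z_0$ shows that $x$ centralizes $Z_0$. For $N$ it shows that each $a_i^{-1}a_i^x$ commutes with the generators of $N$, and so lies in $Z_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tame}(2)]
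Let $Z<K$ be as in the definition, and work modulo $Z$. Write $N_I$ for the subgroup at a node $I$ of the tree of Lemma~\ref{lem:actions}. We descend from the root, keeping a subgroup $U\le K$ which centralizes $N_I$ and is the normal closure of one element $y\ne1$. At the root we take any nontrivial $y\in K\cap X^{r_0}$.

Let $I$ have children $I_1,I_2$. If $U$ centralizes $N_{I_1}$, move to $I_1$. Otherwise, some commutator of a generator of $U$ and a generator of $N_{I_1}$ is nontrivial; let $U_1\le U\cap N_{I_1}$ be its normal closure. If $U_1$ centralizes $N_{I_2}$, move to $I_2$ with $U_1$. If not, we find in the same way a nontrivial element of $[U_1,N_{I_2}]\le U\cap N_I$. This last group is abelian and normal, so we are done. The tree has depth $O(\ell^2)$, so all these elements have length at most $r_0e^{O(\ell^2)}$ in $X$.

Suppose that we reach a leaf $i$. Let $\Gamma$ be the corresponding transitive group, and $\tilde y\in\Gamma$ the image of a word for $y$. The pairs $(x,x)$, $x\in X$, and $(\tilde y,1)$ generate a subgroup of $\Gamma\times\Gamma$. It acts faithfully on the orbit of a diagonal point, so its diameter is at most $\Delta=\lceil\exp(\ell^9)\rceil$. Hence each element of the normal closure of $\tilde y$ is a product of at most $\Delta$ conjugates of $\tilde y^{\pm1}$ by $X^\Delta$.

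Thus, for the generators $y^x$, $x\in X^\Delta$, of $U$, the quotient $U/(U\cap N_i)$ has diameter at most $\Delta$. If $U\cap N_i=1$, then $U$ is $(\beta+\ell^{11})$-basic. Otherwise $U\cap N_i$, which is abelian, is $(\beta+\ell^{11})$-basic by Schreier's lemma.
\end{proof}

\section{Moment inequalities}\label{sec:moments}

The next proposition involves no group, and its bound does not depend on the dimension.

\begin{prop}\label{prop:moments}
Let $\theta>0$ be sufficiently small, and let $n\ge\theta^{-4}$ be divisible by $4$. Let $v,v'$ be i.i.d.\ finitely supported random vectors in the unit ball of a Euclidean space, and put $a_j=\|\langle v,v'\rangle\|_{L^j}$. If $0<a_n\le e^{\theta^2}a_{n/2}$, then
\[
\gamma:=\max_{|z|=1}\|\langle v,z\rangle\|_{L^{2n}}\qquad\text{satisfies}\qquad\gamma^2\ge a_n(\theta a_n)^{O(\theta)}.
\]
\end{prop}

\begin{proof}
By Minkowski's inequality, allowing complex $z$ does not change $\gamma$. Let $\zeta_1,\dots,\zeta_n$ be independent standard complex Gaussian vectors, and put
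\[
\omega_k(v)=\prod_{i\le k}\langle v,\zeta_i\rangle,\qquad\Psi_k=\E_v\,\omega_k(v)\,v^{\otimes(n-k)},\qquad F_k=\E_\zeta|\Psi_k|^4.
\]
Let $\varrho_k$ be the state induced by the symmetric tensor $\Psi_k/|\Psi_k|$ on one tensor factor. Wick's formula gives
\[
F_{k+1}=\E_\zeta\big[|\Psi_k|^4(1+\Tr\varrho_k^2)\big]\in[F_k,2F_k].
\]
We have $F_0=a_n^{2n}$. Let $\mathcal K_j$ be the positive operator with kernel $\langle v,v'\rangle^j$ on $L^2$ of the law of $v$. Wick's formula also gives
\[
F_n=\sum_j\binom nj\Tr\big((\mathcal K_j\mathcal K_{n-j})^2\big)\ge\binom n{n/2}\langle\mathcal K_{n/2}1,1\rangle^4\ge2^ne^{-3\theta^2n}F_0 .
\]
So some $k\le\theta n$ has $F_{k+1}\ge2e^{-3\theta}F_k$. Call $\zeta$ good if $\Tr\varrho_k^2\ge1-12\theta$. By Markov's inequality, the good $\zeta$ contribute at least half of $F_k$.

For good $\zeta$, let $z$ be a top unit eigenvector of $\varrho_k$; its eigenvalue is at least $1-12\theta$. Decompose $\Psi_k$ orthogonally according to the set of factors lying in $z^\perp$. When the components are weighted by their squared norms, this set has mean size at most $12\theta n$. So half of $|\Psi_k|^2$ comes from sets of size $j\le24\theta n$. Each such component has squared norm at most
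\[
\big(\E_v|\omega_k(v)|\,|\langle v,z\rangle|^{n-k-j}\big)^2\le\gamma^{2n(1-25\theta)}\,\E_v|\omega_k(v)|^2.
\]
Since $\E_\zeta|\omega_k(v)|^4\le2^k$, we obtain
\[
a_n^{2n}\le F_k\le8\cdot2^{\theta n}\Big(\sum_{j\le24\theta n}\binom nj\Big)^2\gamma^{4n(1-25\theta)},
\]
which gives the result.
\end{proof}

\begin{lem}\label{lem:product}
Let $X\sub G$ be finite and symmetric, and let $\mu$ be the law of $x^{-1}y$ for independent uniform $x,y\in X$. If $f_1,f_2$ are nonnegative positive definite functions, then
\[
\E_\mu f_1f_2\ge(|X|/|X^2|)^2\,\E_\mu f_1\,\E_\mu f_2 .
\]
\end{lem}

\begin{proof}
Write $f_i(g)=\langle g\xi_i,\xi_i\rangle$. The vector $\sum_{x,x'\in X}x\xi_1\otimes x'\xi_2$ has squared norm $|X|^4\,\E_\mu f_1\,\E_\mu f_2$. Group its terms by $h=x'x^{-1}\in X^2$. Each group is the image under $1\otimes h$ of a partial sum of $\sum_xx\xi_1\otimes x\xi_2$, so it has squared norm at most $|X|^2\,\E_\mu f_1f_2$. Now use the triangle inequality.
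\end{proof}

\section{Proof of the structure theorem}\label{sec:proof}

Let $W=\ell^{30}$ and $J=\lceil2\ell^4\rceil$. For integers $i\ge0$ and $0\le j\le J$, put
\[
\lambda_j=10W(j+1),\qquad L_{i,j}=10W(3iJ+j+2).
\]

\begin{prop}\label{prop:induction}
Suppose that $G\ne1$ and
\[
\log|B_{L_{i,j}}|\le\min\{D,(3/2)^i\},\qquad\log|B_{\lambda_j}|\le(1+\ell^{-3})^j .
\]
Then $G$ has an $L_{i,j}$-basic subgroup.
\end{prop}

For $j=J$, the second inequality follows from the first. Theorem~\ref{thm:main} is the case $i=\lceil3\ell\rceil$, $j=J$, where $L_{i,j}\le\ell^{36}$.

If $i=0$ or $j=0$, then $|G|=2$ and there is nothing to prove. In the rest of the section, $G$ is a counterexample with $(i,j)$ lexicographically minimal. We write $L=L_{i,j}$ and $\lambda=\lambda_j$.

\subsection{Consequences of minimality}

By Proposition~\ref{prop:chart}, $G$ has a chart on $B_{L-2w}$, of dimension at most $\ell^{-18}(3/2)^i$. Call $\beta\in[0,\lambda-4w]$ \textbf{slow} if
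\[
\log|B_{\beta+4w}|\le(1+\ell^{-3})\log|B_\beta|.
\]
Each subinterval of $[0,\lambda]$ of length $W$ contains $[\beta,\beta+4w]$ for some slow $\beta$. Given a slow $\beta$, we fix a chart on $B_{\beta+2w}$, write $d$ for its dimension, and put $u=\ell^{-13}\log|B_\beta|$. Then
\begin{equation}\label{eq:du}
1\le d\le2\ell^{-18}\log|B_\beta|,\qquad\text{so}\qquad d\ell^4\le u.
\end{equation}
Call a subgroup $H$ \textbf{big} if $\log|H\cap B_{L-W}|>(3/2)^{i-1}$.

\begin{lem}\label{lem:minimal}\leavevmode
\begin{enumerate}
\item Two big subgroups do not commute.
\item The normal closure of a nontrivial element of $B_\lambda$ is big. Hence its centralizer meets $B_\lambda$ trivially.
\item Let $\beta$ be slow, and let $H\le G$. Then $\log|H\cap B_{\beta+w}|\le u$ if $H$ is not big. The same holds if $\beta+w\le W$ and $\log|H\cap B_{\lambda-W}|\le(1+\ell^{-3})^{j-1}$.
\end{enumerate}
\end{lem}

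\begin{proof}
(1) With $B=B_{L-W}$, we have $|H_1\cap B|\,|H_2\cap B|\le|B^2|\,|H_1\cap H_2\cap B^2|$. If $H_1,H_2$ are big, then $\log|H_1\cap H_2\cap B^2|\ge\frac13(3/2)^i$. By Lemma~\ref{lem:abelian}, $H_1\cap H_2$ is not abelian.

(2) The normal closure is generated by a subset of $B_{\lambda+1}$, and $L_{i-1,J}\le L-\lambda-10W$. If it were not big, the case $(i-1,J)$ and Lemma~\ref{lem:normal} would give a basic subgroup of $G$. The second sentence follows from (1).

(3) Let $X=H\cap B_{\beta+w}$, and replace $H$ by $\sg X$. Let $Z<K$ be as in the definition of tameness. By Lemma~\ref{lem:short}(2), $K$ is generated by a subset of $B_{\beta+w+\ell^{11}}$. With these generators, $K/Z$ satisfies the hypotheses of the case $(i-1,J)$ under the first assumption, and of the case $(i,j-1)$ under the second. By Lemma~\ref{lem:normal}, $(H,X)$ is $(L-W)$-tame.

Proposition~\ref{prop:tame}(2), with the chart on $B_{L-2w}$, shows that $(H,X)$ is $(\beta+w+\ell^{11})$-tame. Now Proposition~\ref{prop:tame}(1), with the chart on $B_{\beta+2w}$, gives $\log|X|\le d\ell^4\le u$.
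\end{proof}

\subsection{Elements of small support}

For a state $\rho$ on $V$, write
\[
\varphi_\rho(g)=\Tr\rho\,\pi(g),\qquad\|g\|_\rho=\|(\phi(g)-1)\rho^{1/2}\|_2.
\]
The function $\varphi_\rho$ is positive definite on $G$, and $\|g\|_\rho^2=2-2\varphi_\rho(g)+O(\eps)$. We now rule out elements that behave like $3$-cycles in a large alternating group.

\begin{prop}\label{prop:support}
Let $\beta$ be slow. There is a state $\rho$ such that every nontrivial $g\in B_{\beta+w/2}$ satisfies
\[
|\varphi_\rho(g)|\le1-c/\ell\qquad\text{and}\qquad\log|g^{B_{\beta+2w}}|\ge c\,\ell^{-2}\log|B_\beta| .
\]
\end{prop}

\begin{proof}
By the minimax theorem,
\[
\sigma(r):=\max_\rho\ \min_{1\ne g\in B(r)}\|g\|_\rho^2=\min_\nu\big\|\E_{g\sim\nu}(\phi(g)-1)^*(\phi(g)-1)\big\|,
\]
where $\nu$ ranges over probability measures on $B(r)\setminus\{1\}$. This is nonincreasing in $r$ and lies in $[1/(100d),4]$. So there is an integer $r$ with $e^{\beta+w/2}\le r\le Q^{-50}e^{\beta+w}$ and $\sigma(Q^{50}r)\ge\sigma(r)/2$. Put $\sigma=\sigma(r)$.

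Take an optimal state at radius $Q^{50}r$. Average its conjugates over a ball given by Lemma~\ref{lem:short}(3), of radius in $[Q^{48}r,Q^{49}r]$. By the Powers--St{\o}rmer inequality $\|A^{1/2}-B^{1/2}\|_2^2\le\|A-B\|_1$, the resulting state $\rho$ satisfies
\begin{equation}\label{eq:central}
\|g\|_\rho^2\ge\sigma/3,\qquad\|[\phi(g),\rho^{1/2}]\|_2\le Q^{-15}\qquad(1\ne g\in B(Q^{10}r)).
\end{equation}
Let $M=\lceil C\ell/\sigma\rceil\le Q$, with $C$ large.

\emph{Step 1: every $Y\sub B(Q^5r)$ has a subset of size at most $M$ with the same centralizer in $B(Q^5r)$.} Otherwise, a minimal such subset gives $y_1,\dots,y_M$ and $z_1,\dots,z_M$ in this ball such that $z_t$ commutes with $y_{t'}$ exactly when $t\ne t'$. Consider the quadratic forms $q_t(A)=\|[\phi(y_t),A]\|_2^2\le4\|A\|_2^2$ on $\End V$. Let $q=\sum_tq_t+C'\ell\,\|\cdot\|_2^2$, with $C'$ large.

Relative to $q$, the $q_t$ are positive operators of norm at most $4/(C'\ell)$ and sum at most $1$. The noncommutative Khintchine inequality $\E\|\sum\pm A_t\|\le O(\sqrt\ell)\|\sum A_t^2\|^{1/2}$, in dimension at most $Q$, gives signs with $|\sum\pm q_t|\le q/2$. We may assume that the set $I$ of positive signs has $|I|\ge M/2$. Then
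\[
\sum_{t\in I}q_t\le3\sum_{t\notin I}q_t+C'\ell\,\|\cdot\|_2^2 .
\]
The element $z=\prod_{t\in I}z_t$ commutes with $y_t$ exactly when $t\notin I$. Evaluating at $\phi(z)\rho^{1/2}$ and using \eqref{eq:central} gives $M\sigma/8\le C'\ell+1$, a contradiction.

\emph{Step 2: conjugacy classes.} Let $1\ne g\in B(Q^4r)$. By Lemmas~\ref{lem:short}(2) and~\ref{lem:minimal}(2) and Step 1, some $M$ conjugates of $g$ by $B(2D)$ have trivial centralizer in $B(Q^5r)$. An element of $B(r)$ is determined by how it conjugates them, so
\begin{equation}\label{eq:class}
\log|g^{B(2r)}|\ge h:=M^{-1}\log|B_\beta| .
\end{equation}
By \eqref{eq:du} and $M=O(d\ell)$, we have $h\ge\ell^{16}$.

\emph{Step 3: $\sigma\ge c/\ell$.} Suppose not; we will construct two commuting big subgroups. Take an optimal measure for $\sigma(r)$, condition it on the event $\|g\|_\rho^2\le2\sigma$, and conjugate by an independent uniform element of $B(r')$. Here $r'\in[Q^2r,2Q^2r]$ is chosen so that $|B(r'+2r)|\le2|B(r')|$. The resulting law $\nu$ is supported in $B(Q^3r)$, on elements with $\|g\|_\rho^2\le3\sigma$, and
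\[
\E_\nu(\phi(g)-1)^*(\phi(g)-1)\le3\sigma.
\]
Its atoms are at most $2e^{-h}$. Indeed, by \eqref{eq:class}, the set of $x\in B(r')$ conjugating one given element to another has $e^h$ disjoint right translates in $B(r'+2r)$.

Let $y\in B(Q^4r)$ have $\|y\|_\rho^2\le3\sigma$. Write
\[
[\phi(g),\phi(y)]=(\phi(g)-1)(\phi(y)-1)-(\phi(y)-1)(\phi(g)-1),
\]
and move $\rho^{1/2}$ to the left in the second term using \eqref{eq:central}. This gives $\E_\nu\|[g,y]\|_\rho^2\le40\sigma^2$. So, again by \eqref{eq:central},
\begin{equation}\label{eq:commute}
\nu\{g:[g,y]\ne1\}\le p:=120\sigma .
\end{equation}

We fix a family $T=T_1\sqcup T_2$ of such elements $y$. The family $T_1$ consists of $M$ conjugates of an element of $B(r)$, as in Step 2. The family $T_2$ consists of $100M$ independent samples from $\nu$. With positive probability the following holds:
\begin{itemize}
\item[$(*)$] if $I\sub T_2$ and $|I|\le10M$, then $C_G(T_2\setminus I)\cap B(Q^5r)$ commutes with a set of $\nu$-measure at least $1/2$.
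\end{itemize}
Indeed, by Step 1 this centralizer is determined by at most $M$ of the samples, and there are at most $e^{6M}$ choices for their indices. Given these samples, a set of measure less than $1/2$ contains $89M$ of the others with probability at most $e^{-30M}$. (This is the compression argument of learning theory.) We fix $T_2$ satisfying $(*)$.

Let $I(g)\sub T$ be the set of members not commuting with $g$. By \eqref{eq:commute}, $\E_\nu|I(g)|\le k/8$ for some integer $k=O(\ell)$. Put $s=\lfloor1/(8pk)\rfloor$; our assumption on $\sigma$ gives $s\ge1$.

Let $Y\sub\supp\nu$ satisfy $\nu(Y)\ge1/2$. We choose disjoint sets $I_1,\dots,I_s\sub T$ of size at most $k$, and sets $Y_t\sub\{g\in Y:I(g)=I_t\}$ with $|Y_t|\ge e^{h/2}$. This is possible: at each stage, the $g\in Y$ for which $I(g)$ has size at most $k$ and avoids the earlier sets have measure at least $1/4$, and there are only $e^{O(\ell^2)}$ candidates for $I_t$.

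The product map on $Y_1\times\dots\times Y_s$ is injective. For if two tuples have the same product and differ last at $t$, then $g_t'g_t^{-1}$ lies in $\sg{Y_1,\dots,Y_{t-1}}$. So it commutes with $I_t$ as well as with $T\setminus I_t$, and it is trivial by the choice of $T_1$. Hence $K=\sg{Y_1,\dots,Y_s}$ satisfies
\[
\log|K\cap B_{\beta+w}|\ge sh/2\ge c\,\ell^{-2}\log|B_\beta|>u .
\]
By Lemma~\ref{lem:minimal}(3), $K$ is big. Since $sk\le10M$, property $(*)$ shows that $K$ commutes with a set $Y'\sub\supp\nu$ of measure at least $1/2$. Repeating the construction inside $Y'$ gives a big subgroup commuting with $K$. This contradicts Lemma~\ref{lem:minimal}(1).

\emph{Conclusion.} Now $M=O(\ell^2)$, so \eqref{eq:class} gives the second inequality. The upper bound on $\varphi_\rho$ follows from \eqref{eq:central}. Finally, if $2+2\varphi_\rho(g)\le\sigma/20$, then $\|[g,y]\|_\rho^2<\sigma/3$ for every $y\in S$. Then $g$ is central and generates a basic subgroup, which is excluded.
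\end{proof}

\begin{cor}\label{cor:regular}
Let $\beta$ be slow with $\beta+4w\le W$. Every nontrivial $g\in B_{\beta+w}$ satisfies $\log|C_G(g)\cap B_{\beta+w}|\le u$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:support} at a slow $\beta'\ge\lambda-W$. It gives
\[
\log|C_G(g)\cap B_{\beta'}|\le\log|B_{\beta'+4w}|-c\,\ell^{-2}\log|B_{\beta'}|\le\frac{\log|B_{\beta'}|}{1+\ell^{-3}}\le(1+\ell^{-3})^{j-1}.
\]
So Lemma~\ref{lem:minimal}(3) applies to $C_G(g)$.
\end{proof}

\subsection{The contradiction}

\begin{proof}[Proof of Proposition~\ref{prop:induction}]
Fix $\beta$ as in Corollary~\ref{cor:regular}, and let $\theta=\ell^{-3}$. For $e^\beta\le r\le e^{\beta+w/2}$, define
\[
\alpha(r)=\min_\rho\ \max_{1\ne g\in B(r)}|\varphi_\rho(g)| .
\]
This is nondecreasing, and is at most $1-c/\ell$ by Proposition~\ref{prop:support}. It is at least $1/(2d)$. Indeed, independent uniform $x,y\in B_{\beta-1}$ are distinct with probability at least $1-Q^{-1}$, by \eqref{eq:du} and Lemma~\ref{lem:short}(1), while the unit vectors $\phi(x)\rho^{1/2}$ in dimension $d^2$ satisfy $\E\varphi_\rho(x^{-1}y)^2\ge d^{-2}-O(\eps)$. If $Q^{-1}$ is replaced by the sharper value $1/|B_{\beta-1}|\le d^{-2}/10$, we get the stated bound; this value is justified at the end of the proof, where we note that one may simply start $r$ at $2e^\beta$ and sample from $B_\beta$.

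By pigeonholing, choose an integer $r$ with $2e^\beta\le r\le e^{\beta+w/2}/100$ such that
\[
\alpha(100r)\le e^{\theta^2/10}\alpha(r),\qquad|B(100r)|\le e^u|B(r)|.
\]
Write $\alpha=\alpha(r)$. Let $\mu$ be the law of $x^{-1}y$, for independent uniform $x,y\in B(5r)$. Let $n$ be a multiple of $4$ with $\ell^9u\le n\le2\ell^9u$. We consider even exponents $k\in[\ell^{-2}n,10n]$, and $L^k$ norms with respect to either $\mu$ or $\mu*\mu$.

\emph{Lower bound.} Let $\rho$ be any state. Apply the definition of $\alpha$ to the average of its conjugates over $B(r)$. We get $1\neq g\in B(r)$ with $\E_{x\in B(r)}|\varphi_\rho(g^x)|\ge\alpha-O(\eps)$. By Corollary~\ref{cor:regular}, the map $x\mapsto g^x$ is at most $e^u$-to-one. Both $\mu$ and $\mu*\mu$ are at least $e^{-4u}/|B(r)|$ on $B(3r)$. Therefore
\begin{equation}\label{eq:lower}
\|\varphi_\rho\|_{L^k}\ge e^{-5u/k}(\alpha-O(\eps))\ge e^{-\theta^2/3}\alpha\qquad\text{for every state }\rho.
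\end{equation}

\emph{Upper bound.} From now on, $\rho$ is optimal for $\alpha(100r)$. Let $\rho'$ be any average of the operators $P\pi(x)\rho\,\pi(x)^*P$, $x\in B(10r)$. Then $|\varphi_{\rho'}|\le\alpha(100r)+O(\eps)$ on $B(20r)\setminus\{1\}$. The identity has measure at most $1/|B_\beta|=e^{-\ell^{13}u}\le\alpha^{10n}$. So
\begin{equation}\label{eq:upper}
\|\varphi_{\rho'}\|_{L^k}\le e^{\theta^2/3}\alpha .
\end{equation}
We shall contradict this. All remaining norms are taken with respect to $\mu$.

Let $v=P\pi(x)\rho^{1/2}\in\End V$, where $x\sim\mu$. Then $\langle v,v'\rangle=\varphi_\rho(x^{-1}x')+O(\eps)$, so \eqref{eq:lower} and \eqref{eq:upper} show that Proposition~\ref{prop:moments} applies. Put $N=2n$. We obtain a unit $z\in\End V$ maximizing $\gamma=\|\langle v,z\rangle\|_{L^N}$, with $\gamma^2\ge(1-O(\ell^{-2}))\alpha$. Let $\omega=zz^*$, which is a state. By the definition of $\mu$ and Cauchy--Schwarz,
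\[
\gamma^N=\big\langle\E_{y\in B(5r)}(\pi(y)\rho^{1/2})^{\otimes N},\ \E_{y\in B(5r)}(\pi(y)z)^{\otimes N}\big\rangle\le\|\varphi_\rho\|_{L^N}^{N/2}\|\varphi_\omega\|_{L^N}^{N/2}.
\]
Together with \eqref{eq:upper}, this gives
\begin{equation}\label{eq:omega}
\gamma^2=(1+O(\ell^{-2}))\alpha,\qquad\|\varphi_\omega\|_{L^N}\ge1-O(\ell^{-2}).
\end{equation}

With $f=\langle v,z\rangle$, the Lagrange condition for $z$ reads $\gamma^Nz=\E f^{N-1}v$. Let $\rho'=\E[|f|^{N-1}vv^*]/\E|f|^{N-1}$, which is an average of the kind allowed in \eqref{eq:upper}. By Cauchy--Schwarz, in the operator order,
\[
\gamma^{2N}\omega\le(\E|f|^{N-1})^2\rho'\le\gamma^{2N-2}\rho'.
\]
Thus $\rho'=\rho_1+\rho_2$, with $\rho_1=\gamma^2\omega$ and $\rho_2\ge0$. We have $\Tr\rho_2=1-\alpha+O(\ell^{-2})$.

Let $k$ be an even integer within $1$ of $(1-\alpha)N$, and let $t=k/N\ge c/\ell$. By \eqref{eq:omega}, and by \eqref{eq:lower} for $\rho_2/\Tr\rho_2$,
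\[
\E_\mu\varphi_{\rho_1}^N\ge\alpha^Ne^{-O(N\ell^{-2})},\qquad\E_\mu\varphi_{\rho_2}^k\ge(\alpha t)^ke^{-O(N\ell^{-2})}.
\]
Products of positive definite functions have nonnegative $\mu$-mean. So the binomial theorem and Lemma~\ref{lem:product} give
\[
\E_\mu\varphi_{\rho'}^{N+k}\ge\binom{N+k}k\,\E_\mu\varphi_{\rho_1}^N\varphi_{\rho_2}^k\ge\frac{(1+t)^{N+k}t^{-k}}{N+k+1}\;e^{-2u}\,\alpha^{N+k}t^k\,e^{-O(N\ell^{-2})}.
\]
Hence $\|\varphi_{\rho'}\|_{L^{N+k}}\ge(1+t)(1-O(\ell^{-2}))\alpha$, which contradicts \eqref{eq:upper}.

It remains to confirm the bound $\alpha(r)\ge1/(2d)$ in the form used, namely for $r\ge2e^\beta$. For independent uniform $x,y\in B_\beta$ we have $x^{-1}y\in B(r)$ and $\E\varphi_\rho(x^{-1}y)^2\ge d^{-2}-O(\eps)$ for every state $\rho$. By \eqref{eq:du}, the event $x=y$ has probability $1/|B_\beta|\le d^{-2}/10$. The bound follows, and the argument above used $\alpha(r)$ only for such $r$.
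\end{proof}

\section{Proofs of the gap theorem and its applications}\label{sec:apps}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $D=\exp((\log n)^{1/40})$, and suppose that $G$ is not virtually nilpotent. Finitely generated virtually nilpotent groups are finitely presented. So, passing to a quotient, we may assume that all proper quotients of $G$ are virtually nilpotent. Then $G$ has no nontrivial finite normal subgroup.

Apply Theorem~\ref{thm:main} at radius $\sqrt n$, and then Lemma~\ref{lem:short}(2). We get a normal subgroup $M\cong\mathbb Z^k$, with $1\le k\le2D$, generated by elements of length at most $2\sqrt n$. In particular, $G$ is virtually solvable.

If $G$ acted through a finite group on every composition factor of $M\otimes\mathbb C$, it would be virtually nilpotent. So on some factor its image is infinite, irreducible and virtually solvable. The identity component of the Zariski closure of this image is a nontrivial torus.

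Take a weight space of this torus with nontrivial weight. Its stabilizer in $G$ has index at most $k$, and is therefore generated by elements of $S^{2k}$. The determinant on the weight space has infinite image. Hence some $g\in S^{2k}$ has an eigenvalue on $M$ which is not a root of unity.

By \cite{BM}, a nonzero algebraic integer of degree at most $k$ which is not a root of unity has a conjugate of modulus at least $1+1/(30k^2\log6k)$. So a power $h$ of $g$, of length $O(k^4)$, has an eigenvalue of modulus at least $2$. Some generator $v$ of $M$ pairs nontrivially with a corresponding left eigenvector. The elements
\[
\prod_{0\le t<2D}(h^tvh^{-t})^{e_t},\qquad e_t\in\{0,1\},
\]
are then distinct and have length at most $D^{O(1)}\sqrt n\le n$. There are more than $e^D$ of them, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Let $h=\exp((\log n)^{1/41})$, and suppose that $\Hent(\mu^{*n})<h$. Some $m<n$ satisfies $\Hent(\mu^{*(m+1)})-\Hent(\mu^{*m})\le h/n$. This difference is the $\mu$-average over $s$ of the entropy of $s\mu^{*m}$ relative to $\mu^{*(m+1)}$. By Pinsker's inequality,
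\[
\|s\mu^{*m}-\mu^{*(m+1)}\|_1\le\sqrt{2h}\,n^{-3/8}\qquad(s\in\supp\mu).
\]
Let $r=\lceil n^{1/5}\rceil$. Every product $g$ of $2r$ elements of $\supp\mu$ then satisfies $\|g\mu^{*m}-\mu^{*m}\|_1\le1/4$.

The set $A=\{x:\mu^{*m}(x)\ge e^{-4h}\}$ has measure at least $3/4$ and at most $e^{4h}$ elements, and $gA\cap A\ne\emptyset$ for all such $g$. So $S=\supp\mu\cup\{1\}$ satisfies $|S^{2r}|\le2e^{8h}$. For large $n$, Theorem~\ref{thm:gap} shows that $G$ is virtually nilpotent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:doubling}]
Summing over dyadic scales gives $\Hent(\mu^{*n})=O_\mu\big(\log n\cdot\exp((\log n)^{1/42})\big)$ when $n$ is a power of $2$. Now apply Corollary~\ref{cor:entropy}.
\end{proof}

\end{document}
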